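\documentclass[a4paper,10pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{corX}[thmX]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Cat}{\mathrm{Cat}_{\mathrm{ad}}}
\newcommand{\Mot}{\mathcal{M}\mathrm{ot}}
\newcommand{\Cyc}{\mathrm{CycSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\rTHH}{\widetilde{\mathrm{THH}}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\Calk}{\mathrm{Calk}}
\newcommand{\Kc}{K^{\mathrm{cn}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\rU}{\widetilde{\mathcal{U}}}
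\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bg}{\mathrm{big}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Cyclotomic spectra as the Postnikov completion of prestable motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute all truncations of the canonical $t$-structure on the category of prestable motives of Levy--Liang--Sosnilo: topological Hochschild homology identifies the Postnikov completion of connective motives with connective cyclotomic spectra. Thus $\THH$, with its cyclotomic structure, is the universal connective finitary localizing invariant of additive categories.

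It follows that every finitary localizing invariant which is bounded below on connective ring spectra is a functor of $\THH$. We also show that topological cyclic homology is the limit of algebraic $K$-theory along the Postnikov tower of a motive.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Algebraic $K$-theory is characterized by a universal property among localizing invariants \cite{BGT13}. The invariants used to compute it are given instead by a construction: one forms the cyclic bar complex $\THH$, finds a circle action and Frobenius maps on it, and builds $\TC$ from these \cite{NS18}. One would like to know whether this structure is forced by the axioms of a localizing invariant, and whether there are other invariants that are equally computable.

What makes $\THH$ computable is that it is connective on connective rings. Negative $K$-groups show that $K$-theory does not share this property. The goal of this paper is to prove that connectivity characterizes $\THH$, together with all of its cyclotomic structure.

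The setting for such a statement was introduced by Levy, Liang and Sosnilo \cite[\S7]{LLS}. They construct the universal finitary localizing invariant $\U\colon\Cat\to\Mot$ of additive categories, whose target is the category of \emph{prestable motives}. It has a canonical $t$-structure, with connective part $\Mot_{\geq0}$ generated by the objects $\U(B)$. They use $\THH$ to see that the heart is nonzero, and they ask whether $\THH$ detects connectivity. Our main result describes the whole bounded part of this $t$-structure.

\begin{thmX}[Theorem \ref{main}]\label{A}
Let $\Cyc_{\geq0}$ be the category of connective cyclotomic spectra.
\begin{enumerate}
\item For every $n\geq0$, topological Hochschild homology induces an equivalence
\[\Mot_{[0,n]}\xrightarrow{\ \sim\ }\Cyc_{[0,n]}.\]
In particular $\Mot^\heartsuit\simeq\Cyc^\heartsuit$, and $\Cyc_{\geq0}$ is the Postnikov completion of $\Mot_{\geq0}$.
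\item For every separated presentable prestable category $\mathcal D$, composition with $\THH$ is an equivalence onto the category of finitary localizing invariants:
\[\Fun^L(\Cyc_{\geq0},\mathcal D)\xrightarrow{\ \sim\ }\Loc_\omega(\Cat,\mathcal D).\]
\item A bounded below motive $X$ is connective if and only if $\THH(X)$ is connective.
\end{enumerate}
\end{thmX}

The definition of $\Mot$ mentions neither a circle nor a Frobenius, so Theorem \ref{A} can be read as an intrinsic construction of cyclotomic spectra. The $t$-structure on the right is that of Antieau--Nikolaus \cite{AN21}, who identify its heart, in the $p$-typical case, with derived $V$-complete Cartier modules. Part (3) fails without the boundedness assumption (Remark \ref{sharp}). Together these two facts answer the last question of \cite[\S7.3]{LLS}.

For invariants with values in spectra, the theorem says that trace methods already account for everything that is bounded below.

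\begin{corX}[Corollary \ref{bounded}]\label{B}
Let $E\colon\Cat\to\Sp$ be a finitary localizing invariant such that $E(R)$ is bounded below for each connective ring spectrum $R$. Then $E\simeq\overline E\circ\THH$ for a unique colimit-preserving functor $\overline E\colon\Cyc_{\geq0}\to\Sp$. In particular:
\begin{enumerate}
\item $E$ inverts $\THH$-equivalences and preserves sifted colimits of connective ring spectra.
\item If $E(\bS)\to E(\bS[x])$ is an equivalence, then $E=0$.
\item If $E$ takes rational values, it is cyclic homology with coefficients: $E\simeq(M\otimes\THH)_{h\bT}$ for a bounded below rational spectrum $M$ with an action of the circle $\bT$.
\end{enumerate}
\end{corX}

The unit of $\Mot$ corepresents $K$-theory \cite[\S7]{LLS}, so we write $K(X)$ for the spectrum of maps from the unit to a motive $X$. We obtain a description of $\TC$ in terms of $K$-theory alone.

\begin{thmX}[Theorem \ref{trace}]\label{C}
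For every additive category $B$, the cyclotomic trace $K(B)\to\TC(B)$ is the canonical map
\[K(B)\longrightarrow\lim_n K\big(\tau_{\leq n}\U(B)\big).\]
For every prime $p$, the trace $K/p\to\TC/p$ is initial among the maps from $K/p$ to finitary localizing invariants with bounded below values.
\end{thmX}

The proof of Theorem \ref{A} has two parts. First, we compute maps out of the reduced motives of free algebras and find that they agree with maps of cyclotomic spectra (Theorem \ref{corep}). This produces a section of $\THH$. Second, we show that free algebras generate the connective motives up to objects of higher connectivity (Corollary \ref{generate}). Iterating the second statement shows that the section is an inverse after any truncation.

The closest earlier result is Efimov's theorem that the reduced motive of $\bS[x]$ corepresents $\TR$ on connective rings in the localizing motives of \emph{stable} categories \cite{Efi25b}. It builds on the description of $\TR$ by curves in $K$-theory due to Hesselholt \cite{Hes96} and McCandless \cite{McC}. Theorem \ref{corep} is an analogue for additive categories. Efimov's argument passes through nonconnective rings, on which our invariants are not defined, so we give a different proof. It uses the Toeplitz extension on Fock space, as in \cite{Pim97}, and reduced powers of categories, in the spirit of asymptotic morphisms \cite{CH90} and of the treatment of inverse limits in \cite{Efi25a}. Lemma \ref{cell} is an additive form of an argument of Land--Tamme \cite{LT23}. Harpaz--Nikolaus--Saunier \cite{HNS} give a universal property of $\THH$ of a different kind, among invariants of a category together with a bimodule.

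\subsection*{Outline}
In section \ref{s1}, we recall the cyclotomic spectra of free algebras and prove a duality statement for them.

In section \ref{s2}, we compute maps out of their motives.

In section \ref{s3}, we show that a surjection of rings induces a map of motives with connective fiber, and deduce the generation statement.

In section \ref{s4}, we prove Theorem \ref{A}.

In section \ref{s5}, we deduce Corollary \ref{B} and Theorem \ref{C}, and list some questions.

\subsection*{Conventions and notations}
\begin{itemize}
\item Categories are $\infty$-categories. We write $\Map$ for mapping anima and $\map$ for mapping spectra.
\item $\Cat$ is the category of small idempotent-complete additive categories. A \emph{ring} is a connective $\mathbf E_1$-ring, which we identify with its category of finitely generated projective modules. Every object of $\Cat$ is a filtered colimit of rings.
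\item A \emph{short exact sequence} in $\Cat$ is a fully faithful functor followed by the map to its cofiber. A \emph{localizing invariant} sends $0$ to $0$ and short exact sequences to cofiber sequences. It is \emph{finitary} if it preserves filtered colimits.
\item $\Mot$ and $\Mot_{\geq0}$ are the categories $\Mot_{\mathrm{pst}}$ and $\Mot^{\mathrm{cn}}_{\mathrm{pst}}$ of \cite{LLS}. Thus $\Fun^L(\Mot,\mathcal E)\simeq\Loc_\omega(\Cat,\mathcal E)$ for cocomplete stable $\mathcal E$, and $\Mot_{\geq0}$ is generated by the $\U(B)$ under colimits and extensions.
\item An object is \emph{$\infty$-connective} if it is $n$-connective for all $n$. A prestable category is \emph{separated} if its only such object is $0$.
\item $\Cyc$ and $\TC$ are the integral versions of \cite{NS18}. A cyclotomic spectrum is connective if its underlying spectrum is. This $t$-structure is left complete \cite{AN21}.
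\item $K$ is nonconnective $K$-theory. For $B\in\Cat$, its connective cover $\Kc(B)$ is the group completion of $B^\simeq$ \cite{HS}.
\end{itemize}

\section{Preliminaries: free algebras and cyclotomic spectra}\label{s1}

We first collect the known results on which the proof depends.

\begin{itemize}
\item[(P1)] Fully faithful functors in $\Cat$ are stable under pushout. Let $B^{\bg}\supset B$ be obtained by adjoining countable sums and retracts, and put $\Calk(B)=B^{\bg}/B$. Every localizing invariant vanishes on $B^{\bg}$. See \cite[\S\S6--7]{LLS}.
\item[(P2)] The functor $\Kc\colon\Cat\to\Sp$ preserves filtered colimits and small products. The statement on products is due to C\'ordova Fedeli \cite{CF23}.
\item[(P3)] A nilpotent extension of additive categories induces an isomorphism on $K_i$ for $i\leq0$, and the trace identifies its relative $K$-theory with its relative $\TC$ \cite{DGM13,ES22}.
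\item[(P4)] Colimits of cyclotomic spectra are computed on underlying spectra, and by \cite[Proposition II.1.5]{NS18}
\begin{equation}\label{eq}
\map_{\Cyc}(Y,X)\simeq\mathrm{Eq}\Big(\map_{\bT}(Y,X)\rightrightarrows\prod_p\map_{\bT}(Y,X^{tC_p})\Big).
\end{equation}
\end{itemize}

Let $L$ be a finite set and $W$ the free monoid on $L$. Put $F=\bS[W]$, the free ring on $V=\bS^{\oplus L}$. For $n\geq1$, let $F_n$ be the ring of the pointed monoid obtained from $W$ by collapsing the words of length $\geq n$. These rings are augmented over $\bS$, and a tilde denotes the fiber of the augmentation on an invariant.

The cyclic bar construction decomposes according to nonempty cyclic words $\omega$ (see \cite{HM97,Spe21}):
\[\rTHH(F)=\bigoplus_\omega Y_\omega,\qquad \rTHH(F_n)=\bigoplus_\omega Y_{\omega,n}.\]
Here $Y_\omega\simeq\Sigma^\infty_+\bT/C_e$, where $e$ is maximal such that $\omega$ is an $e$-th power. The Frobenius $\varphi_p$ maps the summand of $\omega$ to the Tate construction on the summand of $\omega^p$. On $Y_\omega$ it is induced by the identification of $\bT/C_e$ with the $C_p$-fixed points of $\bT/C_{pe}$. The map $Y_\omega\to Y_{\omega,n}$ is an equivalence if $\omega$ has length less than $n$. For fixed $n$, the connectivity of $Y_{\omega,n}$ tends to infinity with the length of $\omega$, because a $q$-simplex has total length at most $(q+1)(n-1)$.

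Each cyclic word is a power of a unique primitive one. Hence $\rTHH(F)$ is a countable sum of copies of the cyclotomic spectrum $\rTHH(\bS[x])$. Following \cite{McC}, put
\[\TR(X)=\map_{\Cyc}(\rTHH(\bS[x]),X).\]
Filter \eqref{eq} by the length of words. This writes $\TR(X)$ as the limit of a tower whose $e$-th layer is the fiber of
\[X^{hC_e}\to\prod_{p\mid e}(X^{tC_p})^{h(C_e/C_p)}.\]
For bounded below $X$ this fiber is $X_{hC_e}$, by the Tate orbit lemma; see also \cite{KMN}. So if $X$ is connective, then $\TR(X)$ is connective and $\pi_0\TR(X)\to\pi_0X$ is surjective.

\begin{de}
A \emph{free sum} is an additive category $A=\bigoplus_{i\in I}F^i$, where $I$ is countable and each $F^i$ is a free ring on a finite set. It is augmented over $\bigoplus_I\bS$. Let $\mathcal T^{\mathrm{cyc}}\subset\Cyc_{\geq0}$ be the full subcategory spanned by the objects $\rTHH(A)$.
\end{de}

The category $\mathcal T^{\mathrm{cyc}}$ is closed under countable sums, and it freely generates all connective cyclotomic spectra in the following sense.

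\begin{prop}\label{proj}
The restricted Yoneda functor identifies $\Cyc_{\geq0}$ with the category $\mathcal P_{\Sigma_{\omega_1}}(\mathcal T^{\mathrm{cyc}})$ of presheaves carrying countable sums to products. Consequently, a functor from $\mathcal T^{\mathrm{cyc}}$ to a cocomplete category which preserves countable sums extends uniquely to a colimit-preserving functor on $\Cyc_{\geq0}$.
\end{prop}
\begin{proof}
Each object of $\mathcal T^{\mathrm{cyc}}$ corepresents a countable product of copies of $\TR$. This functor preserves $\omega_1$-filtered colimits by \eqref{eq}. It is exact and preserves connectivity, so the skeleton filtration shows that it preserves geometric realizations of connective objects. Moreover $\TR$ is conservative on bounded below objects, since it surjects onto the lowest homotopy group.

Thus the restricted Yoneda functor is conservative and preserves $\omega_1$-filtered colimits and geometric realizations. The representables generate its target under these colimits \cite[Appendix C]{LLS}. Hence the unit of the adjunction with its left adjoint is an equivalence, and by conservativity so is the counit.
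\end{proof}

We next express maps out of $\rTHH(F)$ as curves. The element
\[\kappa=1-\sum_{\ell\in L}\ell\otimes\ell\]
is a unit in $\lim_nF\otimes F_n$. It gives compatible classes $\kappa_n\in K_1(F\otimes F_n)$, which vanish under both augmentations. Their traces are compatible maps of cyclotomic spectra $\Sigma\bS\to\rTHH(F)\otimes\rTHH(F_n)$. For one generator, an equivalence of the following form is due to McCandless \cite{McC}. We need to know that this particular class induces it.

\begin{prop}\label{duality}
For a bounded below cyclotomic spectrum $X$, the classes $\kappa_n$ induce an equivalence
\[\map_{\Cyc}(\rTHH(F),X)\xrightarrow{\ \sim\ }\lim_n\Omega\,\TC\big(X\otimes\rTHH(F_n)\big).\]
\end{prop}
\begin{proof}
The class $\kappa_n$ is the image of the unit $u=1-\sum\ell$ of $F_n$ under the diagonal $F_n\to F\otimes F_n$. So its trace has components only in the summands $Y_\omega\otimes Y_{\omega,n}$. If $\omega$ has length less than $n$, this component is a $\bT$-equivariant composite
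\[\Sigma\bS\xrightarrow{\gamma_\omega}Y_\omega\xrightarrow{\mathrm{diag}}Y_\omega\otimes Y_\omega .\]
On integral homology, $\gamma_\omega$ is the $\omega$-part of the Dennis trace $u^{-1}du=-\sum_{w,\ell}w\,d\ell$. The group $\mathrm{HH}_1(\bZ[W])$ is the kernel of $w\,d\ell\mapsto w\ell-\ell w$. Its $\omega$-part is generated by the sum of the $w\,d\ell$ over all words $w\ell$ representing $\omega$. Thus $\gamma_\omega$ is a fundamental class of the circle $\bT/C_e$. The adjoint map $\Sigma DY_\omega\to Y_\omega$ is therefore a homology isomorphism of finite spectra, hence an equivalence.

We now compare the two sides term by term, using \eqref{eq}. By the connectivity estimate, $X\otimes\rTHH(F_n)=\prod_\omega X\otimes Y_{\omega,n}$. Homotopy fixed points and Tate constructions commute with this product, which is uniformly bounded below. For each $\omega$ the tower in $n$ is eventually constant. The map on the first terms of the equalizers is thus the product of the maps
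\[\map_{\bT}(Y_\omega,X)\to\Omega(X\otimes Y_\omega)^{h\bT},\]
which we have just seen to be equivalences.

On the second terms, fix $p$. The target is $\prod_{\omega'}\Omega((X\otimes Y_{\omega'})^{tC_p})^{h\bT}$. The factor of $\omega'$ vanishes unless $\omega'=\omega^p$, since otherwise $Y_{\omega'}$ is a finite free $C_p$-complex. The map to the factor of $\omega^p$ is the projection to the factor of $\omega$, followed by
\[\map_{\bT}(Y_\omega,X^{tC_p})\simeq\Omega(X^{tC_p}\otimes Y_\omega)^{h\bT}\xrightarrow{\varphi_p}\Omega\big((X\otimes Y_{\omega^p})^{tC_p}\big)^{h\bT}.\]
The group $C_p$ acts trivially on the finite complex $Y_{\omega^p}$, so $(X\otimes Y_{\omega^p})^{tC_p}\simeq X^{tC_p}\otimes Y_{\omega^p}$. By the description of the Frobenius, the last map is an equivalence.
\end{proof}

\section{Maps out of free algebras}\label{s2}

In this section we impose no condition on filtered colimits. Let $\U_0\colon\Cat\to\Mot_0$ be the initial localizing invariant with values in an idempotent-complete stable category. It exists after enlarging the universe: take the stable category freely generated by $\Cat$, form the Verdier quotient by the localization relations, and complete idempotents. Localizing invariants and natural transformations between them extend uniquely to exact functors on $\Mot_0$ and natural transformations between those. The objects $\U_0(B)$ generate $\Mot_0$ as a thick subcategory.

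\begin{thm}\label{corep}
For every free sum $A$ and every $X\in\Mot_0$, the functor $\THH$ induces an equivalence
\[\map_{\Mot_0}(\rU_0(A),X)\xrightarrow{\ \sim\ }\map_{\Cyc}(\rTHH(A),\THH(X)).\]
\end{thm}

Write $A=\bigoplus_iF^i$ with $F^i=\bS[W_i]$, and consider the localizing invariants
\[E(B)=\map(\rU_0(A),\U_0(B)),\qquad G(B)=\prod_i\lim_n\Omega\widetilde K(B\otimes F^i_n),\]
where $\widetilde K$ is taken relative to $B$. The units $\kappa$ define a class in $\pi_0G(\rU_0A)$, and hence a transformation $c\colon E\to G$. By (P3) and Proposition \ref{duality}, the map in Theorem \ref{corep} is identified with $c$. We will construct an inverse to $c$.

\subsection{Reduced powers}
For $B\in\Cat$, put $B^*=\colim_k\prod_{m\geq k}B$. It sits in a short exact sequence
\[\bigoplus_{\bN}B\to\prod_{\bN}B\to B^*,\]
which is a filtered colimit of split ones. The next lemma allows us to construct natural transformations by working only with categories of this form.

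\begin{lem}\label{section}
Let $H\xrightarrow{\theta}E\xrightarrow{c}G$ be transformations of spectrum-valued functors on $\Cat$ which preserve finite products. Suppose that $E$ and $G$ are localizing and that $c\theta$ is an equivalence on $B^*$ for every $B$. Then there is a transformation $s\colon G\to E$ with $cs\simeq\id$ and $sc\theta\simeq\theta$.
\end{lem}
\begin{proof}
The shift $\sigma(b_0,b_1,\dots)=(0,b_0,b_1,\dots)$ acts on the sequence above. For a functor $J$ preserving finite products, put
\[J^+(B)=\fib\big(1-\sigma\colon J(B^*)\to J(B^*)\big).\]
The diagonal $\delta\colon B\to\prod B$ satisfies $\delta\simeq\sigma\delta\oplus\iota$, where $\iota(b)=(b,0,\dots)$ lands in $\bigoplus B$. In $B^*$ this becomes $\delta\simeq\sigma\delta$, and we obtain a transformation $\eta_J\colon J\to J^+$.

If $J$ is localizing, the action of $1-\sigma$ on the cofiber sequence $J(\bigoplus B)\to J(\prod B)\to J(B^*)$ gives a connecting map
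\[\partial\colon J^+(B)\to\cofib\big(1-\sigma\colon J(\textstyle\bigoplus B)\to J(\bigoplus B)\big).\]
The sum functor $\bigoplus B\to B$ is $\sigma$-invariant, so it maps this cofiber to $J(B)$. Let $\rho_J\colon J^+\to J$ be the composite. Since $(1-\sigma)\delta\simeq\iota$, the map $\partial\eta_J$ is induced by $\iota$. Hence $\rho_J\eta_J\simeq\id$. All of this is natural in $B$ and $J$.

By assumption $(c\theta)^+$ is invertible. Put $s=\rho_E\,\theta^+\,((c\theta)^+)^{-1}\,\eta_G$. Then $cs\simeq\rho_G\eta_G\simeq\id$, and $sc\theta\simeq\rho_E\theta^+\eta_H\simeq\rho_E\eta_E\theta\simeq\theta$.
\end{proof}

Define the category of noncommutative power series by $B[[W]]=\lim_nB\otimes F_n$. Idempotents and equivalences lift along nilpotent extensions, so all objects of $B\otimes F_n$ and of $B[[W]]$ are induced from $B$. Over a reduced power, the $K$-theory of power series is continuous.

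\begin{lem}\label{continuity}
For every $B$ and $j$, the map
\[\pi_j\Kc(B^*[[W]])\to\lim_n\pi_j\Kc(B^*\otimes F_n)\]
is bijective, and the tower on the right has vanishing $\lim^1$.
\end{lem}
\begin{proof}
Write $\prod^*_m=\colim_k\prod_{m\geq k}$. Suppose given a tower $(M_{m,n})_n$ of abelian groups for each $m$, with transition maps $r$. Let $\nu$ run over the functions $\bN\to\bN_{\geq1}$ tending to infinity, ordered so that slower functions come later. This poset is filtered. We claim that
\begin{equation}\label{slow}
\colim_\nu{\prod_m}^*M_{m,\nu(m)}\xrightarrow{\ \sim\ }\lim_n{\prod_m}^*M_{m,n},\qquad{\lim_n}^1{\prod_m}^*M_{m,n}=0.
\end{equation}
An element of the limit is represented by elements $a^n_m$ such that $ra^{n+1}_m=a^n_m$ for $m\geq k_n$, where we may take $k_n$ strictly increasing. It is the image of $(a_m^{\nu(m)})_m$, where $\nu(m)$ is the largest $n$ with $k_n\leq m$, and is $1$ if there is none. In the same way, an element which dies at every level $n$ dies for some slower $\nu$. Finally, given $(b^n_m)$, the elements $a^n_m=\sum_{n\leq j\leq m}r^{j-n}b^j_m$ satisfy $a^n_m-ra^{n+1}_m=b^n_m$ for $m\geq n$. This proves \eqref{slow}. Passing to homotopy groups, we see that the first formula also holds for towers of spectra.

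Since $F_n$ is a finite sum of copies of $\bS$, we have $B^*\otimes F_n\simeq(B\otimes F_n)^*$. Applying \eqref{slow} to mapping spectra shows that
\[\colim_\nu{\prod_m}^*B\otimes F_{\nu(m)}\longrightarrow B^*[[W]]\]
is fully faithful. It is essentially surjective, because all objects of the target are induced from $B^*$. Now apply (P2), and then \eqref{slow} with $M_{m,n}=\pi_j\Kc(B\otimes F_n)$.
\end{proof}

\subsection{The Toeplitz functor}
We begin with an index calculation. Let $M',M\colon C\to B^{\bg}$ be additive functors, and let $\phi$ be an equivalence between their composites with $B^{\bg}\to\Calk(B)$. Since $\U_0(B^{\bg})=0$, it determines a loop in $\Map(\U_0C,\U_0\Calk(B))$, and hence an element
\[\ind(\phi)\in\pi_0\map(\U_0C,\U_0B).\]
The index is additive under composition. We fix the sign so that for a functor $N\colon C\to B$ the map $0\to N$ has index $[N]$.

\begin{lem}\label{index}
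Let $f\colon M'\to M$ be a natural transformation. If $f$ is pointwise split injective and its cokernel $N$ takes values in $B$, then $\ind(f)=[N]$. If $f$ is pointwise split surjective and its kernel $N$ takes values in $B$, then $\ind(f)=-[N]$.
\end{lem}
\begin{proof}
It suffices to treat the universal case, where $C$ is the category of split injections in $B^{\bg}$ with cokernel in $B$. Every object of $C$ is a sum of an identity map and a map $0\to N$, and there are no maps from objects of the first kind to objects of the second. So we have a short exact sequence $B\to C\to B^{\bg}$, and $\U_0B\to\U_0C$ is an equivalence. After restriction to $B$, the formula is our normalization. The second statement is proved in the same way, using the objects $N\to0$.
\end{proof}

Let $F^\vee=\colim_nF_n^\vee$ be the degreewise $\bS$-linear dual of $F$. It is an $F$-bimodule with basis $W$. Duality transposes partial bijections, so this bimodule is the linearization of the following commuting partial actions on $W$. The left action $t_\ell$ deletes a final letter $\ell$, and the right action $a_\ell$ deletes an initial letter $\ell$.

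For $b=(b_n)\in B[[W]]$, put $\hat b=\lim_nb_n$. This is a right $F$-module in the category of spectrum-valued additive presheaves on $B$. Define
\[\Phi(b)=\hat b\otimes_FF^\vee.\]
If $b$ is induced from $b_1\in B$, then $\hat b=\prod_Wb_1$, and $b_1\otimes F\to\hat b$ becomes an equivalence after applying $-\otimes_F\bS$. The same then holds for $-\otimes_FF_n$ and $-\otimes_FF^\vee$. Hence
\[\hat b\otimes_FF_n\simeq b_n,\qquad\Phi(b)\simeq\colim_nb_n\otimes_{F_n}F_n^\vee\simeq\bigoplus_Wb_1.\]
Thus $\Phi$ is a functor $B[[W]]\to B^{\bg}$, natural in $B$.

The right action gives a natural transformation $a=(a_\ell)\colon\Phi\to\Phi^{\oplus L}$. It is pointwise split surjective with kernel $b_1$, so it is invertible in $\Calk(B)$. Let $x_\ell$ be the components of its inverse. As $F$ is free, these natural endomorphisms define the \emph{Toeplitz functor}
\[\Theta\colon B[[W]]\to\Fun^{\mathrm{add}}(F,\Calk(B)).\]
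For the free sum $A$, put
\[H(B)=\Omega\widetilde{\Kc}\Big(\prod_iB[[W_i]]\Big),\]
taken relative to $\prod_iB$. The product of the Toeplitz functors lands in $\Fun^{\mathrm{add}}(A,\Calk(B))$. By group completion it induces a natural map
\[\theta\colon H(B)\to\Omega\map(\U_0A,\U_0\Calk(B))\simeq\map(\U_0A,\U_0B)\to E(B).\]
The next two lemmas compute $\theta$ in the two ways that we need.

\begin{lem}\label{first}
For each $i$ and $n$, the component $H(B)\to\Omega\widetilde K(B\otimes F^i_n)$ of $c\theta$ is homotopic, up to a universal sign, to the map induced by the projection. Consequently $c\theta$ is an equivalence on every $B^*$.
\end{lem}
\begin{proof}
Drop the index $i$, and let $y_\ell$ denote left multiplication by $\ell$ on $F_n$. By the definition of $c$ and $\theta$, the component in question sends $b$ to the boundary of the loop given by the automorphism
\[1-\sum_\ell x_\ell\otimes y_\ell=a^{-1}(a-y)\]
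of $\Phi(b)\otimes F_n\in\Calk(B\otimes F_n)$. In other words, it is induced by the index of this automorphism of the functor $\Phi\otimes F_n$. Both $a$ and $a-y=(a_\ell-y_\ell)_\ell$ are natural transformations in $(B\otimes F_n)^{\bg}$.

The right module $F_n^\vee$ over the free ring $F$ has the standard resolution
\[F_n^\vee\otimes V\otimes F\to F_n^\vee\otimes F\to F_n^\vee.\]
Its degreewise dual is a fiber sequence of $F$-$F_n$-bimodules
\[F_n\to F^\vee\otimes F_n\xrightarrow{a-y}(F^\vee\otimes F_n)^{\oplus L}.\]
Apply $\hat b\otimes_F-$. The last term becomes projective and the first becomes $b_n$. So $a-y$ is pointwise split surjective, and its kernel is the projection functor $b\mapsto b_n$. The kernel of $a$ is the functor $b\mapsto b_1\otimes F_n$, which induces zero on reduced $K$-theory. The first statement now follows from Lemma \ref{index}.

By (P3), $\widetilde K(B\otimes F_n)$ agrees with its connective version. By (P2) and Lemma \ref{continuity}, the homotopy groups of $H(B^*)$ and of $G(B^*)$ are both identified with $\prod_i\lim_n\pi_*\Omega\widetilde K(B^*\otimes F^i_n)$. Under these identifications $c\theta$ is $\pm\id$.
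\end{proof}

\begin{lem}\label{second}
The inclusion $\rU_0(A)\to\U_0(A)$ lies in the image of $\theta\colon\pi_0H(A)\to\pi_0E(A)$.
\end{lem}
\begin{proof}
The units $\kappa$ form an automorphism of the object $(F^i)_i$ of $\prod_iA[[W_i]]$, and so give a class in $\pi_0H(A)$. Its image under $\theta$ is the restriction to $\rU_0(A)$ of the index of an automorphism of a functor $A\to\Calk(A)$. We describe this automorphism on one summand $F=F^i$. It is
\[1-\sum_\ell t_\ell\otimes y_\ell\quad\text{acting on}\quad F^\vee\otimes F,\]
where $y_\ell$ is left multiplication on the second factor, and the source ring acts through the $x_\ell$.

To keep track of coherences we use a model in ordinary categories. Let $\mathcal G$ be the $1$-category of countable sets and partial bijections, two of these being identified if they agree outside a finite set. It is the localization of the category of partial bijections at the inclusions of cofinite subsets, since these admit a calculus of fractions \cite[Theorem 7.2.8]{Cis19}. Hence linearization induces a functor $\mathcal G\to\Calk(\bS)$.

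In $\mathcal G$, the operators $x'_\ell(w)=\ell w$ commute with the $t_\ell$. The map $a\colon W\to L\times W$ is a $t$-equivariant isomorphism there, and the $x'_\ell$ are the components of its inverse. So $x_\ell\simeq x'_\ell$ as endomorphisms of $F^\vee$ with its $t$-action in $\Calk(\bS)$. Since $F$ is free, the commuting actions $(x,t)$ are therefore equivalent to the linearization of the strictly commuting actions $(x',t)$.

With the action $x'$, the linearization of $W$ is the regular left module $F$. The map $r\colon L\times W\to W$, $(\ell,w)\mapsto w\ell$, is an $x'$-equivariant isomorphism in $\mathcal G$, and the $t_\ell$ are the components of its inverse. Our automorphism is thus $(r-y)r^{-1}$, where
\[r,\ r-y\colon F\otimes V\otimes F\to F\otimes F\]
are maps of $F$-bimodules. The map $r-y$ is the standard resolution of the diagonal bimodule $F$. The cokernel of $r$ is $F$, with the left action factoring through the augmentation.

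These descriptions on the summands assemble to natural transformations of functors $A\to A^{\bg}$. By Lemma \ref{index}, the index is $[\id_A]-[\epsilon]$, where $\epsilon$ is the composite $A\to\bigoplus_I\bS\to A$. Its restriction to $\rU_0(A)$ is the inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corep}]
By Lemmas \ref{section} and \ref{first}, there is a transformation $s\colon G\to E$ with $cs\simeq\id$ and $sc\theta\simeq\theta$. It extends to $\Mot_0$, where $E$ becomes the functor corepresented by $\rU_0(A)$. By Lemma \ref{second}, $sc$ fixes the inclusion $\rU_0(A)\to\U_0(A)$. This inclusion is split, so $sc$ fixes the identity of $\rU_0(A)$. By the Yoneda lemma $sc\simeq\id$, and $c$ is an equivalence.
\end{proof}

\section{Generation of connective motives}\label{s3}

We now return to the finitary category $\Mot$. The following results do not hold for $K$-theory in place of $\U$, because of negative $K$-groups. They use only that every additive category has a connective motive.

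Given a ring $P$ and a map $v\colon Q\to P$ from a connective spectrum, let $P/\!/Q$ be the initial ring under $P$ in which $v$ is equipped with a nullhomotopy.

\begin{lem}\label{cell}
The fiber of $\U(P)\to\U(P/\!/Q)$ is connective.
\end{lem}
\begin{proof}
Let $\mathcal L$ be the additive category freely generated by three objects $p_0,z,p_1$, a morphism $p_0\to z$, and a map $Q\to\map(z,p_1)$. It is triangular, with $\map(p_0,p_1)=Q$. Therefore the full subcategory $\mathcal K$ generated by $p_0$ and $p_1$ is freely generated by these two objects and a map $Q\to\map(p_0,p_1)$. The map $v$ defines a functor $\mathcal K\to P$ sending both objects to the free module of rank one. Put $\Lambda=\mathcal L\sqcup_{\mathcal K}P$.

By (P1), the functor $P\to\Lambda$ is fully faithful. Its cofiber is $\mathcal L/\mathcal K\simeq\bS$, generated by $z$. Let $D\subset\Lambda$ be the full subcategory generated by $z$. A functor out of $\Lambda$ which kills $z$ is the same as a functor out of $P$ together with a nullhomotopy of $v$. So $\Lambda/D\simeq P/\!/Q$, and we have two cofiber sequences
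\[\U(P)\to\U(\Lambda)\to\U(\bS),\qquad\U(D)\to\U(\Lambda)\to\U(P/\!/Q).\]
They identify the fiber of $\U(P)\to\U(P/\!/Q)$ with the fiber of $\U(D)\to\U(\bS)$. The object $z$ gives a section of the latter map. Hence the fiber is a retract of $\U(D)$, which is connective.
\end{proof}

\begin{prop}\label{surj}
If a map of rings $P\to R$ is surjective on $\pi_0$, then the cofiber of $\U(P)\to\U(R)$ lies in $\Mot_{\geq1}$.
\end{prop}
\begin{proof}
Put $P_0=P$. Given $P_k\to R$ surjective on $\pi_0$, its fiber $I_k$ is connective. Put $P_{k+1}=P_k/\!/I_k$, with the induced map to $R$. The map $I_k\to I_{k+1}$ is null by construction, so $R\simeq\colim_kP_k$. By Lemma \ref{cell}, each $\U(P_k)\to\U(P_{k+1})$ has cofiber in $\Mot_{\geq1}$. We conclude because $\U$ is finitary and $\Mot_{\geq1}$ is closed under extensions and colimits.
\end{proof}

Applying this to a presentation of a ring gives the generation statement.

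\begin{cor}\label{generate}
The category $\Mot_{\geq0}$ is generated under colimits and extensions by $\Mot_{\geq1}$ and the objects $\rU(F)$, where $F$ runs over the free rings on finite sets.
\end{cor}
\begin{proof}
It suffices to obtain $\U(R)$ for every ring $R$. Choose a free ring $P$ on a set and a map $P\to R\times\bS$ which is surjective on $\pi_0$. By Proposition \ref{surj}, the map
\[\U(\bS)\oplus\rU(P)\simeq\U(P)\to\U(R)\oplus\U(\bS)\]
has cofiber in $\Mot_{\geq1}$. Its component $\U(\bS)\to\U(\bS)$ is the identity. Cancelling this summand gives a map $\rU(P)\to\U(R)$ with the same cofiber. Finally, $\rU(P)$ is a filtered colimit of objects $\rU(F)$.
\end{proof}

\section{Cyclotomic spectra as Postnikov completion}\label{s4}

We now combine the two preceding sections. The finitary localizing invariant $\THH$ extends to a colimit-preserving functor $\Mot\to\Cyc$, which carries $\Mot_{\geq0}$ to $\Cyc_{\geq0}$. The main point is to construct a functor in the other direction.

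\begin{prop}\label{lambda}
There is a colimit-preserving functor $\lambda\colon\Cyc_{\geq0}\to\Mot_{\geq0}$ with $\THH\circ\lambda\simeq\id$, together with a natural map
\[\varepsilon_X\colon\lambda\THH(X)\to X\qquad(X\in\Mot_{\geq0})\]
whose cofiber is $\infty$-connective.
\end{prop}
\begin{proof}
Let $j\colon\Mot_0\to\Mot$ be the exact functor extending $\U$. Let $\mathcal T\subset\Mot_0$ be the full subcategory spanned by the objects $\rU_0(A)$ for free sums $A$. By Theorem \ref{corep}, $\THH$ restricts to an equivalence $\mathcal T\simeq\mathcal T^{\mathrm{cyc}}$. Countable coproducts in $\mathcal T$ are therefore given by sums of the categories $A$. Since $\U$ is finitary, $j\colon\mathcal T\to\Mot_{\geq0}$ preserves them. By Proposition \ref{proj} it extends to a colimit-preserving functor $\lambda$. The composite $\THH\circ\lambda$ is the identity on $\mathcal T^{\mathrm{cyc}}$, hence everywhere.

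In terms of Proposition \ref{proj}, the right adjoint of $\lambda$ sends $X$ to the presheaf $t\mapsto\Map(jt,X)$ on $\mathcal T$. Let $Y\in\Mot_0$ be a retract of some $\U_0(B)$. Theorem \ref{corep} gives maps
\[\Map_{\Cyc}(\THH(t),\THH(Y))\xleftarrow{\ \sim\ }\Map_{\Mot_0}(t,Y)\to\Map_{\Mot}(jt,jY),\]
natural in $t\in\mathcal T$ and in $Y$. By adjunction we obtain a natural map $\lambda\THH(Y)\to jY$. It is an equivalence when $Y\in\mathcal T$.

Taking $Y=\U_0(B)$ gives a transformation $\lambda\THH\to\U$ of finitary localizing invariants. By the universal property of $\Mot$, it extends to a transformation $\varepsilon$ of colimit-preserving endofunctors of $\Mot$, with target the identity. The source of $\varepsilon$ is the composite
\[\Mot\to\Sp(\Cyc_{\geq0})\to\Mot\]
of the extensions of $\THH$ and $\lambda$. So it agrees with $\lambda\THH$ on $\Mot_{\geq0}$.

Put $Z=\cofib(\varepsilon)$. This functor preserves colimits, carries $\Mot_{\geq0}$ into itself, and kills each $\rU(F)$. Suppose that $Z(\Mot_{\geq0})\subset\Mot_{\geq k}$. Then $Z(\Mot_{\geq1})\subset\Mot_{\geq k+1}$, and Corollary \ref{generate} gives $Z(\Mot_{\geq0})\subset\Mot_{\geq k+1}$. By induction, $Z(X)$ is $\infty$-connective for every connective $X$.
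\end{proof}

We can now prove the main theorem, in a slightly more precise form.

\begin{thm}\label{main}
The statements of Theorem \ref{A} hold. Moreover, $\THH$ commutes with truncations of bounded below motives, and a bounded below motive $X$ is $\infty$-connective if and only if $\THH(X)=0$.
\end{thm}
\begin{proof}
(1) The colimit-preserving functors $\THH$ and $\lambda$ induce functors $\tau_{\leq n}\THH$ and $\tau_{\leq n}\lambda$ between the categories of $n$-truncated connective objects, compatibly with composition. By Proposition \ref{lambda} they are mutually inverse. Since $\Cyc$ is left complete, we obtain $\lim_n\Mot_{[0,n]}\simeq\Cyc_{\geq0}$.

Let $X\in\Mot_{[0,n]}$. For $m\geq n$, the equivalence at level $m$ preserves $n$-truncated objects, so $\tau_{\leq m}\THH(X)$ is $n$-truncated. By left completeness $\THH(X)$ is $n$-truncated. As $\THH$ also preserves connectivity, it commutes with truncations of bounded below motives.

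(2) View $\mathcal D$ as the connective part of $\Sp(\mathcal D)$. A finitary localizing invariant $E\colon\Cat\to\mathcal D$ extends uniquely to a colimit-preserving functor $\Mot\to\Sp(\mathcal D)$. This extension carries $\Mot_{\geq0}$ to $\mathcal D$, since $\mathcal D$ is closed under colimits and extensions. It therefore preserves $\infty$-connective objects, and so it kills them. Hence $E(\varepsilon)$ is an equivalence $(E\lambda)\circ\THH\simeq E$, natural in $E$. Conversely, $(\overline E\circ\THH)\circ\lambda\simeq\overline E$ naturally in $\overline E\in\Fun^L(\Cyc_{\geq0},\mathcal D)$. Thus $E\mapsto E\lambda$ is an inverse to composition with $\THH$.

(3) After a shift, it suffices to show that if $X$ is connective and $\THH(X)$ is $n$-connective, then $X$ is $n$-connective. In this case $\lambda\THH(X)$ is $n$-connective, and so is the cofiber of $\varepsilon_X$. This proves (3). Letting $n$ vary gives the last statement.
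\end{proof}

\begin{rem}
The functor $\TR$ is $t$-exact on bounded below cyclotomic spectra: it preserves connectivity, and it is corepresented by a connective object. So $\pi_0\rU(\bS[x])$ is a projective generator of the abelian category $\Mot^\heartsuit$, and
\[\mathrm{Hom}_{\Mot^\heartsuit}\big(\pi_0\rU(\bS[x]),\pi_n\U(B)\big)\cong\pi_n\TR(B).\]
\end{rem}

\section{Bounded below invariants and the cyclotomic trace}\label{s5}

It remains to spell out the consequences for invariants with values in spectra.

\begin{cor}\label{bounded}
The statements of Corollary \ref{B} hold.
\end{cor}
\begin{proof}
First, the lower bound is uniform. Otherwise there are rings $R_k$ such that $E(R_k)$ is not $(-k)$-connective. Each $E(R_k)$ is a retract of $E(\prod_kR_k)$, which would then not be bounded below. Since $E$ is finitary, it takes values in some $\Sp_{\geq-k}$ on all of $\Cat$. Theorem \ref{A}(2) now gives $\overline E$. Any colimit-preserving functor $\overline E$ with $\overline E\circ\THH\simeq E$ lands in $\Sp_{\geq-k}$, because $\rTHH(\bS[x])$ generates $\Cyc_{\geq0}$ under colimits. This gives uniqueness.

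Statement (1) follows because $\THH$ preserves sifted colimits of rings. In (2), the functor $\overline E$ kills the generator $\rTHH(\bS[x])$, so it vanishes.

In (3), the functor $\overline E$ takes rational values, so it factors through rationalization. Tate constructions for $C_p$ vanish on rational spectra. Hence rational connective cyclotomic spectra are just connective rational spectra with $\bT$-action. Every colimit-preserving functor from this category to rational spectra has the form $(M\otimes-)_{h\bT}$, where $M$ is its value on the free object.
\end{proof}

The cyclotomic trace is the map $K(X)\to\TC(\THH(X))$ that the functor $\THH$ induces on mapping spectra out of the unit $\mathbf 1=\U(\bS)$.

\begin{thm}\label{trace}
For every connective motive $X$ and every $n\geq0$, the trace is an equivalence
\[K(\tau_{\leq n}X)\xrightarrow{\ \sim\ }\TC(\tau_{\leq n}\THH(X)).\]
Moreover, the statements of Theorem \ref{C} hold.
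\end{thm}
\begin{proof}
Put $Y=\tau_{\leq n}X$, so that $\THH(Y)\simeq\tau_{\leq n}\THH(X)$. For $k\geq0$ we have $\Sigma^kY\in\Mot_{[0,n+k]}$. Theorem \ref{main} gives
\[\Map(\mathbf 1,\Sigma^kY)\simeq\Map(\tau_{\leq n+k}\mathbf 1,\Sigma^kY)\simeq\Map_{\Cyc}(\bS,\Sigma^k\THH(Y)).\]
This proves the first statement. Taking the limit over $n$ and using left completeness of $\Cyc$, we obtain the formula for $\TC(B)$.

By Clausen--Mathew--Morrow \cite{CMM21}, the functor $\TC/p$ preserves colimits on $\Cyc_{\geq0}$, and its values there are $(-1)$-connective. So it defines a finitary localizing invariant with bounded below values. Let $E=\overline E\circ\THH$ be another one.

The functor $K/p$ is corepresented on $\Mot$ by $\Sigma^{-1}\mathbf 1/p$. So the spectrum of transformations $K/p\to E$ is $\Sigma^{-1}E(\bS)/p$. By Theorem \ref{A}(2), transformations $\TC/p\to E$ are the same as transformations $\TC/p\to\overline E$ on $\Cyc_{\geq0}$, or equivalently between the exact extensions to bounded below cyclotomic spectra. There $\TC/p$ is corepresented by $\Sigma^{-1}\bS/p$, so these transformations form the spectrum $\Sigma^{-1}\overline E(\bS)/p$. The trace carries one universal element to the other. Hence restriction along the trace is an equivalence.
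\end{proof}

\begin{rem}\label{sharp}
The boundedness assumption in Theorem \ref{A}(3) is necessary. Let $p$ be odd and put $X=\bS/p[v_1^{-1}]\otimes\U(\bZ)$. Then $\THH(X)=0$, because $\THH(\bZ)$ is a $\bZ$-module. The colimit-preserving extension of $\TC/p$ to $\Mot$ carries bounded below motives to bounded below spectra. It sends $X$ to $\bS/p[v_1^{-1}]\otimes\TC(\bZ)/p$, which is periodic, and nonzero by \cite{BM94}. So $X$ is a nonconnective motive with connective $\THH$, as expected in \cite[\S7.3]{LLS}. Theorem \ref{A}(3) shows that every such example is unbounded below.
\end{rem}

\subsection{Questions}
Theorem \ref{corep} needs no assumption on filtered colimits, but the arguments of sections \ref{s3} and \ref{s4} do. In particular, Corollary \ref{B} does not cover bounded below invariants such as $\TR$ which are not finitary.

\begin{quest}
Does every localizing invariant $\Cat\to\Sp_{\geq0}$, finitary or not, invert $\THH$-equivalences?
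\end{quest}

By Theorem \ref{C}, the fiber of the cyclotomic trace is $\lim_nK(\tau_{>n}\U(B))$. It measures the failure of the Postnikov tower of $\U(B)$ to converge.

\begin{quest}
Which additive categories $B$ have the property that $\varepsilon\colon\lambda\THH(B)\to\U(B)$ is an equivalence?
\end{quest}

\end{document}
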